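# Equilibrium and transport properties of intercalation systems across a first-order transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The relation between the intercalation isotherm and the chemical diffusion coefficient is derived from the hopping dynamics of a lattice gas with direct and host-mediated interactions. We prove that the concentration obeys a nonlinear diffusion equation with $D=\kappa/C$, where $C$ is the exact differential capacity and $\kappa$ is the Green–Kubo conductivity. For attractive interactions, including a non-Vegard response of the host, this holds in every dimension, at every temperature and for every initial profile. In the two-phase region the equation is a Stefan problem. In particular, we obtain the diffusive limit of the Kawasaki dynamics of the Ising ferromagnet at and below its critical temperature.

## I. Introduction

The charging of an insertion electrode and the uptake of hydrogen by a metal are governed by the isotherm $\mu(x)$ and the chemical diffusion coefficient $D(x)$, where $x$ is the guest concentration. Vakarin and Badiali [1] connected the two through
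$$D(x)=D_0\,x(1-x)/C(x),\qquad C=dx/d\mu ,\tag{1}$$
with $\mu$ in units of $kT$. They computed $\mu$ from a mean-field lattice gas with a strain term, and so related the minima of $D$ to the phase boundaries. The flux law and the mobility in (1) are postulates. As those authors point out, the scheme also needs revision near phase coexistence.

A microscopic derivation is difficult in just this region. The Green–Kubo formula gives a candidate for $D$ [2], and Spohn and Yau [3] proved that it is comparable to $1/C$. Recent work gives further variational principles and approximations for it [4,5]. These results do not show that the concentration follows the corresponding equation.

The entropy method [6] does show this for gradient models, whose current is a lattice gradient. Rezakhanlou [7] treated gradient models of continuous spins with phase transitions. The usual hopping rates, however, are not of gradient type and require Varadhan's method [8]. The diffusion equation is then known for product equilibrium states, with error estimates [9]. For interacting equilibrium states it was proved by Varadhan and Yau [10] under strong mixing conditions (see also [11,12]). Those conditions exclude phase transitions. The method uses a spectral gap of order $L^{-2}$ in boxes of side $L$, and this bound can fail at coexistence [13].

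Here we derive the diffusion equation through the transition. First we classify the stationary linear responses of a single phase, using information at one chemical potential only. Then we show that the single phases account for the whole loss of free energy, so that a two-phase mixture carries no current. No relaxation estimate is needed at the transition itself.

## II. Model

### A. Microscopic formulation

The sites $i\in\mathbb Z^d$, $d\ge1$, carry occupation numbers $\eta_i\in\{0,1\}$. We write $|i|$ for the maximum norm, $\Lambda_L=\{|i|\le L\}$, $\tau_i$ for the shifts, and $e$ for any of the $d$ unit vectors. The configuration $\eta^{ij}$ has the occupations of $i$ and $j$ exchanged, and $\eta^{+i}$ has site $i$ filled. Put
$$\nabla_{ij}G=G(\eta^{ij})-G(\eta),\qquad \nabla_i^+G=G(\eta^{+i})-G(\eta).$$

The energy, in units of $kT$, is $H=\sum_iH_0(\tau_i\eta)$. Here $H_0$ is any *local* function, that is, a function of finitely many sites. Many-body forces due to local strain are thus allowed. A uniform strain energy depending only on the total concentration is conserved and plays no part below.

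Our main example is
$$H=\sum_{\{i,j\}}W_{i-j}\eta_i\eta_j-\sum_i\ln\cosh\Big[\sum_j\alpha_{j-i}\big(\eta_j-\tfrac12\big)\Big],\qquad W\le0,\quad\alpha\ge0,\tag{2}$$
with $W$ and $\alpha$ of finite range and arbitrary strength. The second term arises when each host cell has two structures $s_i'=\pm1$, with energy $-s'_i\sum_j\alpha_{j-i}(\eta_j-\frac12)$. The expanded structure then has probability $\frac12[1+\tanh\sum_j\alpha_{j-i}(\eta_j-\frac12)]$. This is a local form of the non-Vegard law of [1], with one boundary at $x=1/2$. For $\alpha=0$, (2) is the Ising lattice gas.

The occupations of a nearest-neighbour bond $b$ are exchanged at a local, translation-covariant rate $c_b>0$ satisfying detailed balance, $c_b(\eta)=c_b(\eta^b)e^{-\nabla_bH}$. Metropolis rates are an example. We assume that $H$ and the rates have cubic symmetry.

The process runs on the torus of side $N$, with generator $N^2\sum_bc_b\nabla_b$. Its profile $x^N(t,u)=\eta_{\lfloor Nu\rfloor}(t)$ lies in the set $\mathcal M$ of measurable functions $\mathbb T^d\to[0,1]$. We give $\mathcal M$ the weak topology, in which it is compact.

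Let $E_i(\eta)$ be the energy difference between site $i$ filled and empty, and $E_\circ$ its value in an empty host. Fix an integer $R$ such that all couplings, $E_i$ and the rates at $i$ reach only distances less than $R$. The letter $K$ denotes positive constants that may change from line to line.

### B. Thermodynamic assumption

We use the following standard facts [14]. The canonical free energies per site of large cubes converge uniformly to a continuous convex function $f$ on $[0,1]$. The isotherm $\mu=f'$ is continuous and nondecreasing, from $-\infty$ to $+\infty$. An interval on which it is constant is a *plateau*. A translation-invariant Gibbs state $\nu$ of concentration $x$ has chemical potential $\mu(x)$.

With $p_i=\eta_ie^{E_i-E_\circ}$ and $v_i=1-\eta_i$, the Gibbs property gives
$$\theta(x):=\frac1{1+e^{E_\circ-\mu(x)}}=\frac{\nu[p_0]}{\nu[p_0+v_0]} .\tag{3}$$
Thus $\theta$ is continuous on $[0,1]$, and $\theta(1-\theta)$ is comparable to $x(1-x)$.

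Call a finite chemical potential **regular** if two conditions hold.

(R1) There is exactly one translation-invariant Gibbs state.

(R2) For some $K$, every $L$ and every boundary condition, the Gibbs measure in $\Lambda_{2L}$ is bounded below by a finite sum $\sum_\gamma\lambda_\gamma\pi_\gamma$, with $\lambda_\gamma\ge0$ and $\sum\lambda_\gamma\ge1-Ke^{-L/K}$. Each probability measure $\pi_\gamma$ has the Gibbs conditional probabilities in $\Lambda_L$ and satisfies
$$\operatorname{Var}_{\pi_\gamma}G\le K\sum_{i\in\Lambda_{2L}}\pi_\gamma[(\nabla_i^+G)^2]\quad\text{for all }G.\tag{4}$$

Our assumption is that **Lebesgue-almost every chemical potential is regular**. A plateau corresponds to a single value of $\mu$, so plateaus are allowed.

## III. Equilibrium properties

### A. The attractive model

**Proposition 1.** *For the Hamiltonian (2), every $\mu\ne\mu_c=\frac12\sum_{j\neq0}W_j$ is regular.*

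Exponential decay of boundary effects in a nonzero field is known for the Ising model [15]. We need it on arbitrary domains, so we give a proof. Step (iii) is the argument of Martinelli and Olivieri [16].

*Proof.* Restore the cell variables. The model becomes an Ising ferromagnet with field $h=(\mu-\mu_c)/2$ on the guest spins $2\eta_i-1$ and no field on the cells. No two cells are coupled. Reversing all spins if necessary, take $h>0$.

A *system* is the Gibbs measure on a finite set of these spins, with some of the couplings to fixed outside spins retained. It is *positive* if all those outside spins are plus. Declare each coupling $J$ between equal spins open with probability $1-e^{-2J}$ [17]. Conditioning a coupling to be closed deletes it. Let $\mathcal C$ be the set of spins joined by open paths to minus outside spins. Given $\mathcal C$, the other spins form a positive system.

(i) *The set $\mathcal C$ stays near the boundary.* Suppose there are $n$ minus outside spins, and let $V$ be the set of their neighbours. Deleting their couplings changes the law of the spins and internal bonds by a factor at most $e^{Kn}$.

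Let $\mathcal C'\supset\mathcal C$ be the union of the minus open clusters meeting $V$. After the deletion, reversing $\mathcal C'$ multiplies the weight by at least $e^{2h}$ per guest spin in $\mathcal C'$. This map is at most $2^{|V|}$-to-one, and $\mathcal C'$ contains at least $(|\mathcal C'|-|V|)/K$ guest spins. Hence $\mathbb E\,e^{|\mathcal C|/K}\le e^{Kn}$, and Jensen's inequality gives $\mathbb E|\mathcal C|\le Kn$.

Now let $B_k=i+\Lambda_k$, suppose that $B_r$ contains no minus outside spin, and put $n_k=\mathbb E|\mathcal C\cap B_k|$. For $k+R\le r$, reveal the part of $\mathcal C$ reached without entering $B_k$. What remains is a system whose minus outside spins lie in $\mathcal C\cap(B_{k+R}\setminus B_k)$. The previous bound gives $n_k\le K(n_{k+R}-n_k)$. Iterating,
$$\mathbb P(i\in\mathcal C)\le Ke^{-r/K}.\tag{5}$$

(ii) *Boundary effects decay.* Consider a positive system, possibly with additional nonnegative fields. The switching lemma [18] gives
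$$\langle s_is_j\rangle-\langle s_i\rangle\langle s_j\rangle=\langle s_is_j\rangle\,\mathbb P(i\text{ is not connected to the ghost vertex}).$$
The connection refers to the sum of two independent random currents, with sources $\{i,j\}$ and $\emptyset$. On this event the first current joins $i$ to $j$ through lattice edges, and vanishes on all ghost edges of that cluster. Given the lattice currents, the ghost currents are independent Poisson variables of prescribed parity. At a guest spin each vanishes with probability at most $1/\cosh h$. The covariance is therefore at most $Ke^{-|i-j|/K}$.

Fix the spins of a positive system outside $B_r$ arbitrarily. By (5), $\mathcal C$ misses $B_{r/2}$ except with probability $Ke^{-r/K}$. Given such a $\mathcal C$, Griffiths' inequalities place $\langle s_i\rangle$ between its values with free and plus conditions outside $B_{r/2}$. Their difference is an integral of covariances with the boundary spins, so it is at most $Ke^{-r/K}$. Thus the spins outside $B_r$ change $\langle s_i\rangle$ by at most $Ke^{-r/K}$. This implies (R1).

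(iii) *Positive systems have a uniform spectral gap.* Couple the single-spin heat-bath dynamics monotonically, $X^-_t\le X_t\le X^+_t$, starting from all minus, equilibrium and all plus. Let $\phi(t)$ be the supremum of $\mathbb P(X_t^+(i)\ne X^-_t(i))$ over spins and positive systems. Comparison with the dynamics in $B_r$ and step (ii) show that $\phi(t)\downarrow0$.

At time $t$, the copies $X^+$ and $X$ differ somewhere in $B_r$ with probability at most $Kr^d\phi(t)$. In that case they differ at $i$ at time $2t$ with probability at most $\phi(t)$. Otherwise $X^+$ is dominated by the dynamics in $B_r$ with plus boundary condition, started from $X_t$. That dynamics dominates $X$, and its unconditional law is below its own equilibrium. Treating $X^-$ likewise, we get
$$\phi(2t)\le Kr^d\phi(t)^2+Ke^{-r/K}.$$
Put $l(t)=-\ln\phi(t)$ and take $r$ proportional to $l(t)$. Then $l(2t)\ge2l(t)-d\ln l(t)-K$. Iteration from a large $t$ gives $\phi(t)\le Ke^{-t/K}$, and hence a uniform gap.

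(iv) For the Gibbs measure in $\Lambda_{2L}$, let $\pi_\gamma$ be the law of the guests given $\mathcal C=\gamma$. Keep only those $\gamma$ that miss $\Lambda_{L+2R}$. Their total weight is controlled by (5), the interactions involving $\Lambda_L$ are untouched, and (iii) gives (4). ∎

### B. Long jumps

From now on $H$ is general. We need a pathwise version of the moving-particle lemma of [3,19].

**Lemma 2.** *Let $Z=i+R\mathbb Ze$ and $j\in Z$. The exchange $(ij)$ is a product of nearest-neighbour exchanges in the segment $[i,j]$, chosen according to the occupations off $Z$ near the segment. Each bond is used at most $K$ times, and the energy stays within $K$ of its initial value. When a bond $b$ is used, the occupations off $Z$ are the initial ones except within distance $R$ of $b$.*

*Proof.* Freeze the sites off $Z$. The energy is then $\sum_{k\in Z}E_k\eta_k$ plus a constant, and the $E_k$ belong to a fixed finite set. We first use exchanges of consecutive points of $Z$, by induction on the number of values of $E_k$ in the interval.

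Let $i=k_0,\dots,k_n$ be the successive points with $E_k=E_i$. Write
$$(k_0k_n)=(k_0k_1)\cdots(k_{n-1}k_n)\cdots(k_0k_1).$$
Each factor preserves the energy. If $k_n\ne j$, also write $(ij)=(ik_n)(k_nj)(ik_n)$.

Each of $(k_lk_{l+1})$ and $(k_nj)$ now occurs at most four times, and the interior points of its interval carry fewer values of $E$. If there are at least two interior points, it is conjugate to the exchange of the extreme ones, through two consecutive exchanges. Otherwise it needs at most three consecutive exchanges. This closes the induction. Finally, each consecutive exchange is a product of $2R-1$ nearest-neighbour ones. ∎

Let $\nu$ be a translation-invariant Gibbs state. A *form* will mean a translation-covariant family $\omega_b\in L^2(\nu)$ whose sum along every closed sequence of exchanges vanishes almost surely. In each finite box a form has a *potential* $F\in L^2(\nu)$, with $\nabla_bF=\omega_b$ for the bonds of the box. The potential is unique up to a function of the particle number in the box and the outside configuration. Thus $\omega_{ij}=\nabla_{ij}F$ is defined for all $i,j$.

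In Lemma 2, the current bond and configuration determine the initial configuration up to $K$ choices, all of comparable weight. Any two sites are joined by a path $\Gamma_{ij}$ made of $d$ such segments and boundedly many further steps. Using $(ik)=(ij)(jk)(ij)$, we can therefore bound $|\omega_{ij}|$ by a sum of at most $K$ terms for each $b\in\Gamma_{ij}$. Each term has tail probabilities at most $K$ times those of $|\omega_b|$. Hence
$$\nu[\omega_{ij}^2]\le K|i-j|\sum_{b\in\Gamma_{ij}}\nu[\omega_b^2],\tag{6}$$
and the variables $\omega_{0j}^2/|j|^2$ are uniformly integrable. Inequality (6) also holds on the torus, with $\omega=\nabla G$ for any function $G$.

### C. Stationary linear response

Let $\nu$ be the state at a regular $\mu$, and put
$$\langle\omega,\omega'\rangle=\tfrac12\sum_e\nu[c_{0e}\,\omega_{0e}\,\omega'_{0e}].$$
The *exact* forms are $\nabla_b\sum_k\tau_kg$, with $g$ local. A form is *harmonic* if it is orthogonal to them, that is, if
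$$\sum_b\nu[c_b\,\omega_b\nabla_bg]=0\quad\text{for all local }g.\tag{7}$$
A uniform gradient $a\in\mathbb R^d$ of the chemical potential corresponds to the form $\chi^a_{ij}=a\cdot(j-i)(\eta_i-\eta_j)$. Let $\omega^a$ be its projection orthogonal to the exact forms. By cubic symmetry,
$$\|\omega^a\|^2=\inf_g\Big\|\chi^a+\nabla\sum_k\tau_kg\Big\|^2=\kappa(\mu)|a|^2 .\tag{8}$$
This is the variational Green–Kubo conductivity [2].

**Proposition 3.** *At a regular $\mu$, every harmonic form equals $\omega^a$ for some $a$.*

This is Varadhan's decomposition [8,10,12], obtained without a spectral gap for the hopping dynamics. The last step of the proof plays the role of the Caccioppoli inequalities of [9,20]. It borrows from Carne [21] the use of Chebyshev polynomials to obtain diffusive locality.

*Proof.* (i) *The slope.* Let $j^*$ be the first vacancy at or after $j$ along the first axis, and put $A(j)=\omega_{0^*j^*}(\eta^{+0^*})$. The distance to a vacancy has exponential tails, so (6) gives $A(j)\in L^1$. Also $A(j+k)=A(j)+A(k)\circ\tau_j$.

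By the ergodic theorem $A(ne)/n$ converges in $L^1$. The last identity makes the limit invariant under all shifts, so it is constant by (R1). Hence $A(j)=a\cdot j+o(|j|)$ in $L^1$, for some $a$.

On $\{\eta_0=\eta_j=0\}$ we have $A(j)=\omega_{0j}(\eta^{+0})$. It follows that $\omega_{0j}-\chi^a_{0j}=o(|j|)$ in $L^1$, and by uniform integrability in $L^2$. The same estimate holds for $\omega^a-\chi^a$, by (6), because the long jumps of an exact form are bounded. Subtracting $\omega^a$, we may assume
$$\delta(r):=\max_{|j|\le r}\nu[\omega_{0j}^2]^{1/2}=o(r).\tag{9}$$
We must show that $\omega=0$.

(ii) *The potential is small.* Let $\Lambda=\Lambda_{2L}$. Let $\tilde\nu$ be the measure on pairs $(\gamma,\eta)$ obtained from $\nu$ by replacing its conditional law in $\Lambda$ with $\lambda_\gamma\pi_\gamma$. Call $g(\gamma,\eta)$ *balanced* if it has mean zero given $\gamma$, the outside configuration and the particle number $N_\Lambda$. We claim that, for balanced $g$ depending only on $\gamma$ and the sites of $\Lambda$,
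$$|\tilde\nu[gF]|\le o(L^{d/2+1})\,\tilde\nu[g^2]^{1/2}.\tag{10}$$
Here $F$ is a potential in any box containing $\Lambda$. The left side does not depend on that choice.

By (4) and the Riesz theorem, there are functions $g_i$, vanishing when $\eta_i=1$, such that for all $G$
$$\pi_\gamma[gG]=\sum_{i\in\Lambda}\pi_\gamma[g_i\nabla_i^+G],\qquad\sum_i\pi_\gamma[g_i^2]\le K\pi_\gamma[g^2].$$
Taking for $G$ an arbitrary function of $N_\Lambda$ shows that $g'=\sum_ig_i$ is again balanced.

We now supply each inserted particle from a reservoir. Choose disjoint sets $S_1,S_2,\ldots\subset R\mathbb Z^d$, each of $K_1|\Lambda|$ sites. Place them farther than $R$ from $\Lambda$, with $S_n$ within distance $KnL$. Given everything else, their occupations are independent, with means $\theta_j$ bounded away from $0$ and $1$. Put $\xi_j=(\eta_j-\theta_j)/[\theta_j(1-\theta_j)]$.

For $j\in S_1$, let $F^0$ and $F^1$ be the values of $F$ at $\eta_j=0$ and $1$. If $\eta_i=0$, then
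$$\nabla_i^+F^0=\omega_{ij}(\eta^{+j})+F^1-F^0 .$$
Averaging over $\eta_j$ turns $F$ into $F^0+\theta_j(F^1-F^0)$, and $\xi_jF$ into $F^1-F^0$. Therefore, with Av denoting the arithmetic mean,
$$\tilde\nu[gF]=\operatorname*{Av}_{j\in S_1}\sum_{i\in\Lambda}\tilde\nu\Big[g_i\,\omega_{ij}\frac{\eta_j}{\theta_j}\Big]+\tilde\nu[\hat gF],\qquad \hat g=\operatorname*{Av}_{j\in S_1}(g'+\theta_jg)\,\xi_j .$$
The first term is at most $KL^{d/2}\delta(KL)\,\tilde\nu[g^2]^{1/2}$ in absolute value. The function $\hat g$ is balanced. By independence, $\tilde\nu[\hat g^2]\le\frac14\tilde\nu[g^2]$ if $K_1$ is large enough.

Repeat the argument for $\hat g$ with the reservoir $S_2$, and so on. The remainders tend to zero, since they can all be evaluated with one fixed potential. Thus
$$|\tilde\nu[gF]|\le KL^{d/2}\,\tilde\nu[g^2]^{1/2}\sum_{n\ge1}2^{-n}\delta(KnL),$$
and (9) gives (10).

(iii) *The form vanishes.* Fix a local function $\psi$ and a bond $b_0$. Define the local function $Y$ by
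$$\nu[YG]=\sum_{i\in\Lambda_n}\nu[\tau_i\psi\;\nabla_{b_0+i}G]\quad\text{for all }G .$$
It satisfies $\|Y\|_\infty\le Kn^d$. Let $\mathcal L=\sum_{b\subset\Lambda_{Mn}}c_b\nabla_b$, where $M$ is a large fixed integer. This operator is self-adjoint in $L^2(\nu)$, and the Schwarz inequality gives $\nu[Y(-\mathcal L)^{-1}Y]\le Kn^d$.

Let $q(P)=PU_{n-1}(P)/n=\sum_{k\le n}q_kP^k$, where $U_{n-1}(\cos\varphi)=\sin n\varphi/\sin\varphi$. Then $q(1)=1$, and the Chebyshev recurrence gives $\sum|q_k|\le3^n$. Moreover,
$$s\,q(e^{-s})^2\le\frac{s}{n^2(e^{2s}-1)}\le\frac1{2n^2}\qquad(s>0).$$
Hence $g=q(e^{\mathcal L})Y$ satisfies
$$\nu[g^2]\le Kn^{d-2},\qquad g=Y+\mathcal LG,\qquad G=\sum_kq_k\int_0^ke^{t\mathcal L}Y\,dt .$$
The function $G$ is local, and $\|G\|_\infty\le K3^nn^{d+1}$.

Take $L=Mn+2R$. Since $\tilde\nu$ is Gibbsian in $\Lambda_L$, both $Y$ and $\mathcal LG$ are balanced, and
$$\sum_{i\in\Lambda_n}\tilde\nu[\tau_i\psi\;\omega_{b_0+i}]=\tilde\nu[gF]+\tfrac12\sum_{b\subset\Lambda_{Mn}}\tilde\nu[c_b\,\omega_b\nabla_bG].\tag{11}$$
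By (10), the first term on the right is $o(n^d)$. In the two sums, replacing $\tilde\nu$ by $\nu$ costs at most a polynomial in $n$ times $3^ne^{-Mn/K}$. This tends to zero for large $M$.

By (7), the last sum then equals minus the sum over bonds not contained in $\Lambda_{Mn}$. Such a bond influences $Y$ within time $n$ only through a chain of $k\ge Mn/K$ successive attempted jumps. The probability of such a chain is at most $(Kn)^k/k!$, which is below $e^{-2n}$ for large $M$. These bonds therefore contribute $o(1)$.

Dividing (11) by $|\Lambda_n|$ gives $\nu[\psi\,\omega_{b_0}]=0$. Since $\psi$ is arbitrary, $\omega=0$. ∎

### D. Probe sites

To identify the vector $a$ we need a microscopic observable that measures $\mu$. Call $i$ a *probe* if all other sites at distance less than $R$ are empty. The configuration off $Z=i+R\mathbb Ze$ determines the probes in $Z$. Given that configuration, they are occupied independently with probability $\theta$, and exchanging two of them preserves the energy.

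Let $i'$ be the next probe after $i$ in $Z$. Let $y_i$ be the occupation of the first probe among $i,i+Re,\dots$. At finite $\mu$ these exist almost surely, and
$$\nu[y_i]=\theta,\qquad y_{i+Re}-y_i=\mathbf 1_{\{i\text{ probe}\}}(\eta_{i'}-\eta_i).\tag{12}$$

**Lemma 4.** *The functional $I_e(\omega)=\frac12\nu[\mathbf 1_{\{0\text{ probe}\}}(\eta_0-\eta_{0'})\,\omega_{00'}]$ satisfies $|I_e(\omega)|\le K\nu[|\omega_{0e}|]$, with $K$ independent of $\mu$. Moreover, $I_e(\omega^a)=R\,\theta(1-\theta)\,a\cdot e$.*

*Proof.* Expand $\omega_{00'}$ by Lemma 2 and shift each bond to the origin. Segments between consecutive probes of one set $Z$ share no bond, so each pair of a bond and a configuration arises in at most $K$ ways. This proves the bound.

Kac's formula gives $\nu[\mathbf 1_{\{0\text{ probe}\}}|0'|]=R$, so $I_e(\chi^a)=R\theta(1-\theta)\,a\cdot e$. On the exact form generated by $g$, (12) shows that $I_e$ equals $\sum_k\nu[(y_{k+Re}-y_k)g]$. Only finitely many lines contribute. On each line the sum telescopes to zero, because $\nu[y_kg]\to\theta\nu[g]$ at both ends. Continuity of $I_e$ completes the proof. ∎

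Forms vanish when $\eta_0=\eta_e$, and $\nu(\eta_0\ne\eta_e)\le4x(1-x)$. Lemma 4 and the Schwarz inequality thus give $\theta(1-\theta)\le K[x(1-x)\kappa]^{1/2}$. Taking also $g=0$ in (8), we recover bounds of the type proved in [3]:
$$K^{-1}x(1-x)\le\kappa(\mu(x))\le Kx(1-x).\tag{13}$$

## IV. Chemical diffusion coefficient

### A. The diffusion equation

Define
$$\Phi(x)=\int_{-\infty}^{\mu(x)}\kappa(\mu')\,d\mu' .$$
Only regular values enter this integral. By (13), $\Phi$ is a Lipschitz function of $\theta$.

**Theorem.** *Let $x^N(0)\to x_0\in\mathcal M$ in probability, with otherwise arbitrary initial laws.*

*(a) Suppose almost every chemical potential is regular. Then for each $t\ge0$ the profile $x^N(t)$ converges in probability to $x(t)$, where $x$ is the unique $\mathcal M$-valued weak solution of*
$$\partial_tx=\Delta\Phi(x),\qquad x(0)=x_0 .\tag{14}$$
*In particular, this holds for the Hamiltonian (2) in every dimension and at every positive temperature.*

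*(b) For any finite-range $H$, without the regularity assumption, if $x_0$ takes all its values in one plateau, then $x^N(t)\to x_0$ in probability for every $t$.*

The proof combines the entropy method [6] with a two-scale limit, as in homogenization [22]. Its last step follows the energy–dissipation approach [23], applied to gradient particle systems in [24].

*Step 1: the local state and its response.* Let $\nu_N\propto e^{-H}$, and let $\rho_t\nu_N$ be the law at time $t\le T$. Let $F_N(t)$ be its mean energy minus its entropy, divided by $N^d$. This is bounded uniformly in $N$ and $t$. The inequality $(r-s)\ln(r/s)\ge2(r-s)^2/(r+s)$ gives
$$-\frac{dF_N}{dt}\ge N^{2-d}\sum_b\nu_N\Big[c_b\frac{(\nabla_b\rho_t)^2}{\rho_t(\eta)+\rho_t(\eta^b)}\Big]\ge N^{2-d}\sum_b\nu_N[c_b(\nabla_b\sqrt{\rho_t})^2].\tag{15}$$

Write $z=(t,x,u)\in[0,T]\times\mathcal M\times\mathbb T^d$. For continuous $\Psi(z,\eta)$ put $\Psi_i=\Psi(t,x^N,i/N,\tau_i\eta)$, and define
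$$m_N[\Psi]=\int_0^T\!dt\operatorname*{Av}_i\nu_N[\rho_t\Psi_i],\qquad w_{N,b}[\Psi]=N\int_0^T\!dt\operatorname*{Av}_i\nu_N[\Psi_i\nabla_{b+i}\rho_t].$$
By (15), the total variation of $w_{N,b}$ on a time interval of length $s$ is at most $K\sqrt s$. For any function $G$ of the configuration,
$$\frac d{dt}\nu_N[\rho_tG]=-\frac{N^2}2\sum_b\nu_N[c_b\nabla_b\rho_t\nabla_bG].\tag{16}$$
One exchange alters a $C^1$ function of finitely many Fourier coefficients of $x^N$ by $O(N^{-d-1})$. The laws of $x^N(t)$ are therefore equicontinuous in $t$.

Pass to a subsequence along which these laws converge to $Q_t$, and $m_N\to m$, $w_{N,b}\to w_b$. Write $m=dz\,\nu_z(d\eta)$, where $dz=dt\,Q_t(dx)\,du$. Almost every $\nu_z$ is translation invariant. It is also reversible for all exchanges, because $w_{N,b}/N\to0$.

For test functions $\Psi^e$ supported in $s<t<s'$, (15) and Young's inequality give
$$\sum_e\Big(w_{0e}[c_{0e}\Psi^e]-\tfrac12m[c_{0e}(\Psi^e)^2]\Big)\le\liminf_N\,[F_N(s)-F_N(s')].$$
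Hence $w_b=\omega_{z,b}\,m$ for some square-integrable $\omega_{z,b}$. With norms taken in $\nu_z$,
$$\int_{s<t<s'}\|\omega_z\|^2dz\le\liminf_N\,[F_N(s)-F_N(s')].\tag{17}$$

Almost every $\omega_z$ is a harmonic form. Covariance follows from the average over $i$. The increments of $\rho_t$ sum to zero along a closed sequence of exchanges. This passes to the limit after a change of variables in each term, which reversibility of $\nu_z$ then undoes.

To obtain (7), integrate (16) in time for $G=N^{-1}\operatorname{Av}_i\Psi(t,x^N,i/N)\,g(\tau_i\eta)$. Here $\Psi$ is smooth and depends on finitely many Fourier coefficients. Both $G$ and $\partial_tG$ are $O(1/N)$, as is the contribution of $\nabla_b\Psi$. The surviving term is $\int\Psi\sum_b\nu_z[c_b\omega_{z,b}\nabla_bg]\,dz$, which must therefore vanish.

Finally, let $G$ be a $C^1$ function of finitely many Fourier coefficients, with functional derivative $G'$. Then (16) gives
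$$Q_{s'}[G]-Q_s[G]=\int_{s<t<s'}J\cdot\nabla G'(x)\,dz,\qquad J(z)\cdot e=-\langle\omega_z,\chi^e\rangle .\tag{18}$$

*Step 2: the local chemical potential.* By Georgii's theorem [14], a translation-invariant measure reversible for all exchanges is a mixture of ergodic Gibbs states, counting the empty and full states. Let $\eta_i^\ell$ be the concentration in $i+\Lambda_\ell$, and let $\bar\eta=\lim_\ell\eta^\ell_0$, which exists $m$-almost surely.

Let $\bar p,\bar v$ be the averages of $p,v$ over $i+\Lambda_\ell$. Let $\bar p',\bar v'$ be those over $i+k+\Lambda_\ell$, and put $X=\bar p\bar v'-\bar v\bar p'$. The identity $\nu_N[v_jp_{j'}G]=\nu_N[p_jv_{j'}G(\eta^{jj'})]$ gives
$$\nu_N[\rho X^2]=-\operatorname*{Av}_{j,j'}\nu_N[p_jv_{j'}\nabla_{jj'}(\rho X)].$$
We have $|\nabla_{jj'}X|\le K\ell^{-d}$ and $|\nabla\rho|\le2\sqrt\rho\,|\nabla\sqrt\rho|+(\nabla\sqrt\rho)^2$. Young's inequality then yields
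$$\nu_N[\rho X^2]\le K\ell^{-d}+K\operatorname*{Av}_{j,j'}\nu_N[(\nabla_{jj'}\sqrt\rho)^2].$$
The ratios $\bar p/(\bar p+\bar v)$ of the two blocks differ by at most $K|X|$. By (3) and the ergodic theorem, we may replace each ratio by $\theta(\eta^\ell)$. Using (6) and (15), we find
$$\int_0^T\!dt\operatorname*{Av}_i\nu_N\big[\rho_t\big(\theta(\eta_i^\ell)-\theta(\eta_{i+k}^\ell)\big)^2\big]\le K\frac{|k|^2}{N^2}+o(1).\tag{19}$$
The error is uniform in $|k|\le N/4$, as $N\to\infty$ and then $\ell\to\infty$.

The function $\theta$ is continuous and its level sets are intervals. By compactness, for $y\in[0,1]$ and a random $Y\in[0,1]$, the difference $|\theta(y)-\theta(\mathbb EY)|$ is uniformly small when $\mathbb E|\theta(y)-\theta(Y)|$ is small. Averaging (19) over $|k|\le\varepsilon N$ thus shows that $\theta(\bar\eta)-\theta(x_\varepsilon(u))\to0$ in $L^2(m)$ as $\varepsilon\to0$. Here $x_\varepsilon$ is the average of $x$ on scale $\varepsilon$.

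Consequently $\theta(\bar\eta)=\theta(x(u))$ almost surely. So $\nu_z$ is a Gibbs state with chemical potential $\mu(x(u))$, and by construction its mean concentration is $x(u)$. Substituting back in (19),
$$\int|\theta(x(u+r))-\theta(x(u))|^2dz\le K|r|^2 .$$
Hence $\theta(x)\in H^1(\mathbb T^d)$ almost surely, with $\nabla\theta\in L^2(dz)$.

*Step 3: the macroscopic free energy.* Put $\mathcal F(x)=\int f(x(u))\,du$. Let $f_M$ be the convex $C^1$ function on $\mathbb R$ that equals $f$ where $|\mu|\le M$ and is affine beyond. Its derivative $\mu_M$ is a Lipschitz function of $\theta$ on $[0,1]$. With $f_M^*$ the Legendre transform, define on $H^{-1}(\mathbb T^d)$
$$\mathcal F_M(x)=\sup_{\phi\in H^1}\Big\{\langle x,\phi\rangle-\int f_M^*(\phi)\,du\Big\}.$$
For bounded $x$ this equals $\int f_M(x)\,du$. If $\mu_M(x)\in H^1$, then $\mu_M(x)$ is a subgradient. Bounded variations of $x$ show that it is the only one.

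We use the standard properties of Moreau–Yosida regularization [25]. The regularizations have Lipschitz derivatives and increase to $\mathcal F_M$. Their derivatives converge in $H^1$ to the minimal subgradient, and are bounded by its norm. Equation (18) extends to them by Fourier truncation. Dominated convergence then gives
$$Q_{s'}[\mathcal F_M]-Q_s[\mathcal F_M]=\int_{s<t<s'}J\cdot\nabla\mu_M(x)\,dz .\tag{20}$$
Since $f_M\to f$ uniformly on $[0,1]$, the function $t\mapsto Q_t[\mathcal F]$ is continuous on $[0,T]$.

*Step 4: no free energy is hidden at small scales.* We show that $F_N(t)\to Q_t[\mathcal F]$ for $0<t<T$ (compare [26]). Tile the torus by translates $B$ of $\Lambda_\ell$, leaving out a fraction $O(\ell/N)$ of the sites. Up to this error the Shannon entropy obeys
$$\sum_B\operatorname{Ent}(\eta_B\mid\eta_{B^c},N_B)\le\operatorname{Ent}(\eta)\le\sum_B\operatorname{Ent}(\eta_B).$$
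Interactions between blocks cost $O(1/\ell)$ per site, and the entropy of $N_B$ is $O(\ln\ell)$. The right inequality and the Gibbs variational principle therefore give $F_N\ge\operatorname{Av}_B\mathbb Ef(N_B/|B|)-o(1)$.

The left inequality gives the reverse bound, up to the relative entropy of each conditional block law with respect to its canonical Gibbs measure. The logarithmic Sobolev inequality for a finite irreducible chain bounds the mean of this relative entropy by $K_\ell\sum_{b\subset B}\nu_N[(\nabla_b\sqrt{\rho_t})^2]$. By (15), its contribution per site, integrated in time, is $O(K_\ell N^{-2})$.

Average over the positions of the tiling, and let $N\to\infty$ and then $\ell\to\infty$. We obtain
$$\int_s^{s'}F_N\,dt\to\int_{s<t<s'}f(\bar\eta)\,dm=\int_s^{s'}Q_t[\mathcal F]\,dt .$$
The equality holds by Step 2, since $f$ is affine on each level set of $\theta$. As $F_N$ is monotone and the limit is continuous, the convergence is pointwise on $(0,T)$. Letting $s\to0$ and $s'\to T$ in (17),
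$$\int\|\omega_z\|^2dz\le Q_0[\mathcal F]-Q_T[\mathcal F].\tag{21}$$

Regularity has not yet been used. In case (b), Jensen's inequality shows that $x_0$ minimizes $\mathcal F$ at fixed mass. Then (21) gives $\omega=0$, and (18) gives $Q_t=Q_0$. This proves (b).

*Step 5: the current in a single phase.* Fix a Borel set of regular values of full measure, and let $\mathcal R$ be the set of $z$ for which $\mu(x(u))$ belongs to it. On $\mathcal R$, Proposition 3 gives $\omega_z=\omega^{a(z)}$. We claim that $a=\nabla\mu$.

Take $\Psi(t,x,u)$ smooth as in Step 1, supported in a small ball in $u$. Cut the lattice lines of direction $e$ along a hyperplane away from the ball. Define $y_i$ as in Section III D. If no probe lies between $i$ and the cut, use the last probe of $Z$, and set $y_i=0$ if there is none. The second identity in (12) then holds, with right side zero when $i'$ does not exist.

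Along a further subsequence, let $\bar y(z)\in[0,1]$ be the density of the limit of $\Psi\mapsto\int dt\operatorname{Av}_i\nu_N[\rho_t\Psi_iy_i]$. Where $\theta<1$, the $\nu_z$-probability of finding no probe within distance $\ell$ tends to zero as $\ell\to\infty$. Hence $\bar y=\theta$ there.

Since exchanging two probes preserves $\nu_N$,
$$N\!\int\!dt\operatorname*{Av}_i\nu_N[\rho_t\Psi_i(y_{i+Re}-y_i)]=\frac N2\!\int\!dt\operatorname*{Av}_i\nu_N\big[\mathbf 1_{\{i\text{ probe}\}}(\eta_i-\eta_{i'})\nabla_{ii'}(\rho_t\Psi_i)\big].$$
By summation by parts, the left side tends to $-R\int\bar y\,\partial_e\Psi\,dz$.

Expand the right side by Lemma 2. As in Lemma 4, each pair of a bond and a configuration arises at most $K$ times, with bounded weight. The increments of $\Psi_i$ thus contribute $O(N^{-d})$. The terms with $|i'-i|\le\ell$ are local and converge by Step 1.

The remaining terms involve only configurations in a local event $A_\ell$: the bond has unequal occupations, and next to it one of the sets $Z$ has no probe on a stretch of length $\ell/2-K$. By (15) and the Schwarz inequality, they contribute at most $K\,m(A_\ell)^{1/2}$ in the limit. This vanishes as $\ell\to\infty$, because only the full state lacks probes, and it has no unequal occupations.

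The right side therefore tends to $\int\Psi\,I_e(\omega_z)\,dz$, with $I_e=0$ in the empty and full states. Thus $R\,\partial_e\bar y=I_e(\omega_z)\in L^2$. The weak derivative of $\bar y-\theta$ vanishes almost everywhere on its zero set. By Lemma 4, on $\mathcal R$,
$$a=\frac{\nabla\theta}{\theta(1-\theta)}=\nabla\mu,\qquad J=-\kappa\nabla\mu,\qquad\|\omega_z\|^2=\kappa|\nabla\mu|^2 .\tag{22}$$

*Step 6: the current at coexistence.* Off $\mathcal R$, the function $\theta(x)$ takes values in a Lebesgue-null set. The gradient of a Sobolev function vanishes almost everywhere on the preimage of such a set. Inserting (22) in (20) and letting $M\to\infty$ therefore gives
$$Q_0[\mathcal F]-Q_T[\mathcal F]=\int_{\mathcal R}\|\omega_z\|^2dz .$$
Comparison with (21) forces $\omega_z=0$ off $\mathcal R$. Hence $J=-\nabla\Phi(x)$ almost everywhere, and (18) becomes
$$Q_t[G]-G(x_0)=\int_0^tQ_s\big[\langle\Phi(x),\Delta G'(x)\rangle\big]ds .\tag{23}$$

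Let $Q$ and $\tilde Q$ be two solutions of (23). Apply it to the Fourier coefficients $x_k$ and to $|x_k|^2$, and sum over $k\neq0$ with weights $(4\pi^2k\cdot k)^{-1}$. This gives
$$\iint\|x-\tilde x\|^2_{\dot H^{-1}}\,dQ_t\,d\tilde Q_t=-2\int_0^t\!ds\iint\langle x-\tilde x,\Phi(x)-\Phi(\tilde x)\rangle\,dQ_s\,d\tilde Q_s\le0,$$
because $\Phi$ is nondecreasing. The mass is conserved, so $Q_t=\tilde Q_t$ is a point mass at some $x(t)$. By (23) this path solves (14). Every weak solution of (14) yields a solution of (23), so it is unique. All subsequences thus have the same limit. Together with Proposition 1, this proves (a). ∎

### B. Relation to the capacity

Equation (14) is Fick's law with $D=\Phi'$. For almost every $x$, with $1/C=0$ on plateaus,
$$D(x)=\frac{\kappa(\mu(x))}{C(x)},\qquad K^{-1}\frac{x(1-x)}{C(x)}\le D(x)\le K\frac{x(1-x)}{C(x)} .$$
Thus (1) is correct up to a bounded factor, provided $C$ is the exact capacity of $H$. The factor depends on the temperature and the rates, but stays bounded at the critical point.

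Below the critical temperature, $\Phi$ is constant on the miscibility gap $[x_-,x_+]$. The negative diffusion coefficient given by a mean-field loop does not appear on this scale. Instead, (14) is a two-phase Stefan problem. A smooth front between the phases moves with the normal velocity
$$V=-\frac{(\partial_n\Phi)_+-(\partial_n\Phi)_-}{x_+-x_-}.$$

At the critical temperature, the critical isotherm fixes the degeneracy of the equation. For the nearest-neighbour model on the square lattice, it is known that $|x-\frac12|$ is comparable to $|\mu-\mu_c|^{1/15}$ [27]. Hence $|\Phi(x)-\Phi(\frac12)|$ is comparable to $|x-\frac12|^{15}$ near half filling.

## V. Conclusion

The link between capacity and diffusion proposed in [1] follows from the hopping dynamics, once the mean-field mobility and isotherm are replaced by the exact ones. For the attractive model (2), a single equation describes the solid solution, the critical point and the motion of phase boundaries. To our knowledge, this limit had not been derived at or below the critical temperature even for the nearest-neighbour Ising lattice gas with Metropolis rates.

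The result assumes cubic symmetry and finite range, so anisotropic hosts and long-range coherency stresses are not covered. For ordering and staging transitions, part (b) applies, but part (a) depends on the regularity assumption, which we have not verified there. The proof gives no rate of convergence.
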